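\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\usepackage{hyperref}

\newcommand{\term}[1]{\textbf{\textit{#1}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tree}{\mathbb{T}_d}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\hash}{hash}
\let\epsilon=\varepsilon
\let\leq=\leqslant
\let\geq=\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Undecidability of local constraint problems on random regular graphs}
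\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the decision problem for local constraints on the uniformly random $d$-regular graph. A finite list of coloured stars is called asymptotically solvable if, with high probability, the graph has a colouring in which all but $o(n)$ stars belong to the list. We prove that asymptotic solvability is undecidable for every fixed $d\geq 3$, although the corresponding question on the infinite regular tree is a linear program. The asymptotically solvable lists are not even recursively enumerable, so no effective system of sufficient conditions captures them all. It follows that no algorithm decides whether a subshift of finite type on the regular tree supports a typical process in the sense of Backhausz and Szegedy.
\end{abstract}

\maketitle

\section{Introduction}

Random regular graphs are a basic model of sparse graphs, and much of their theory asks which locally defined structures they contain. Proper colourings, independent and dominating sets of a given density, and bisections with few crossing edges are familiar examples. If $o(n)$ errors are tolerated, each of them can be specified by a finite list of allowed coloured stars. Such problems are usually treated one at a time, by moment computations, local algorithms or the interpolation method \cite{BGT}.

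We ask whether a single procedure can treat all of them, and prove that none can. For every fixed $d\geq3$, no algorithm decides whether the random $d$-regular graph has, with high probability, a colouring in which all but $o(n)$ stars come from a given list (Theorem \ref{thm:main}). The graph is the usual uniform one, with no labels, orientation or other input.

The natural setting for the question is local-global convergence \cite{BR,HLS}. Backhausz and Szegedy \cite{BS} call an invariant random colouring of the $d$-regular tree \emph{typical} if it can be modelled on random $d$-regular graphs, and they show that understanding the large scale structure of these graphs amounts to understanding typical processes. They give necessary conditions in the form of entropy inequalities, closely related to Bowen's $f$-invariant \cite{Bow}. Backhausz, Bordenave and Szegedy \cite{BBS} give a sufficient condition of second moment type. To our knowledge it has been open whether the local constraints satisfied by typical processes admit any effective description. There is some evidence in favour of one. Whether a list of stars supports an arbitrary invariant process is a linear program, and in a neighbouring model the satisfiability threshold of random $3$-SAT was recently shown to be computable \cite{OAI}.

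The closest undecidability results concern graphs that can be chosen at will. Cs\'oka \cite{Cs} proved that one cannot decide whether \emph{some} sequence of bounded degree graphs has almost all its neighbourhoods in a given list. His proof encodes tilings in large grids. The refutation of the Aldous--Lyons conjecture \cite{BCLV,BCV} implies that the possible neighbourhood statistics of finite graphs cannot even be approximated \cite{LTV}. In distributed computing, constant time solvability of locally checkable problems is undecidable on grids \cite{NS}, and Reznik \cite{Re} has recently proved the same for trees, using worst case trees that encode a lifted grid. In our question there is no such freedom. The graph is random, almost all its neighbourhoods are the same tree, and substructures of size $o(n)$ have no effect on the answer.

Our reduction has three steps. First we encode a halting problem in the correlation between two runs of a finite automaton that are conditionally independent given their output. Integers are stored as exponents of a fixed number and compared between consecutive positions of a chain, a device found in \cite{Fr} for probabilistic automata and in \cite{Vi} for many-valued logics. We make the comparison exact by an orthogonality relation (Lemma \ref{lem:orth}).

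Second, we force this conditional independence by local constraints on a randomly labelled expander. This may be seen as a local implementation of the copy construction of Zhang and Yeung \cite{ZY}. It measures sets by hashing, as in \cite{Si}. The hash functions follow the pattern ``code, random local map, transposed code'' of \cite{IKOS,DI}, and the distance of the code comes from a unique neighbour argument, as in \cite{SS}.

Third, we find the labelled expander inside the unlabelled random graph. The difficulty is that a colouring free to choose among exponentially many embeddings could choose an exceptional one. We therefore build a locally checkable family of embeddings of subexponential size.

Section \ref{sec:prelim} fixes the definitions and collects the known results we use. Section \ref{sec:undec} proves the main theorem. Section \ref{sec:cons} derives its consequences for axiomatizations and typical processes. A routine recoding argument is left to the Appendix.

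\section{Preliminaries}\label{sec:prelim}

We fix $d\geq 3$. We write $\Tree$ for the $d$-regular tree, and $G_n$ for a uniformly random simple $d$-regular graph on $n$ vertices, where $dn$ is even. An event holds \term{a.a.s.} if its probability tends to $1$. A \term{dart} is an edge with a chosen direction, and $H$ is Shannon entropy with natural logarithms. The symbol $\delta(\epsilon)$ denotes a quantity that is independent of $n$, tends to $0$ with $\epsilon$, and may change from line to line. For instance, a Hamming ball of radius $\epsilon n$ in a space of words of length $O(n)$ over a fixed alphabet has at most $e^{\delta(\epsilon)n}$ elements. Estimates are asserted for large $n$.

\begin{definition}
A \term{star problem} $\Pi$ consists of a finite set of colours and a list of allowed stars, a star being a colour together with a multiset of $d$ colours. The cost of a vertex colouring of a $d$-regular graph $G$ is the number of vertices whose own colour and neighbouring colours do not form an allowed star. The least cost of a colouring is $\cost_\Pi(G)$. We say that
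\begin{itemize}
\item $\Pi$ is \term{asymptotically solvable} if $\cost_\Pi(G_n)/n\to0$ in probability;
\item $\Pi$ is \term{obstructed} if, for some $\epsilon>0$, a.a.s. $\cost_\Pi(G_n)\geq\epsilon n$.
\end{itemize}
\end{definition}

A more liberal format is convenient in constructions. A \term{local problem} colours vertices and darts with finitely many colours and imposes finitely many conditions of two kinds. A \term{local condition} at $v$ depends on the coloured ball of a fixed radius around $v$. A \term{counting condition} has the form $\sum_v c(v)=0$, where the integer $c(v)$ depends on that ball. The cost of a colouring is the number of vertices at which a local condition fails, plus $|\sum_v c(v)|$ for each counting condition. The two notions above extend to local problems. A bound $|X|\geq\gamma n$ with $\gamma$ rational is expressed by asking for a subset of $X$ of size $\gamma n$. The following lemma is proved in the Appendix.

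\begin{lemma}\label{lem:normal}
From a local problem $\Pi$ one can compute a star problem that is asymptotically solvable if $\Pi$ is, and obstructed if $\Pi$ is.
\end{lemma}

We need some standard properties of random regular graphs. See \cite{Wo} for (i), \cite{Bo} for (ii), \cite[Section 4.6]{HLW} for (iii), and \cite{Ja,Wo} for (iv).

\begin{lemma}\label{lem:facts}
There are rational $h,\alpha>0$, depending only on $d$, such that the following hold.
\begin{enumerate}[(i)]
\item For each $\ell$, the expected number of cycles of length at most $\ell$ in $G_n$ is bounded.
\item A.a.s. every set $X$ of at most $n/2$ vertices sends at least $h|X|$ edges to its complement.
\item A.a.s. every set $X$ of at most $3\alpha n$ vertices spans at most $\frac{13}{12}|X|$ edges.
\item The union of an $N$-cycle and a uniform perfect matching of its vertices is simple with probability bounded away from $0$. Conditioned on being simple, it has a.a.s. every isomorphism invariant property that the random cubic graph has a.a.s.
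\end{enumerate}
\end{lemma}

Let $R$ be a uniform perfect matching of $N$ points, and let the points carry labels that are independent of each other and of $R$. Suppose that a function $X$ changes by at most $c$ when one label is changed or two pairs of $R$ exchange partners. Azuma's inequality, applied as in \cite[Theorem 2.19]{Wo}, gives
\begin{equation}\label{eq:conc}
\Prob(|X-\E X|\geq \lambda)\leq 2\exp\bigl(-\lambda^2/(3c^2N)\bigr).
\end{equation}
Next let $I$ be a fixed finite set, and give the points types in $I\times I$, with $N_{ij}$ points of type $(i,j)$ and empirical distribution $\nu$. The number of matchings that always join type $(i,j)$ to type $(j,i)$ is either $0$ or $\prod_{i<j}N_{ij}!\prod_i(N_{ii}-1)!!$. By Stirling's formula,
\begin{equation}\label{eq:types}
\Prob\bigl(R\text{ always joins type }(i,j)\text{ to type }(j,i)\bigr)\leq N^{O(1)}e^{-NH(\nu)/2}.
\end{equation}

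A \term{process} is a random colouring of $\Tree$ with finitely many colours whose law is invariant under automorphisms. It is \term{typical} \cite{BS} if, along some sequence $n_i\to\infty$, independent graphs $G_{n_i}$ almost surely have colourings whose statistics of balls converge to those of the process. It is \term{strongly typical} \cite{BBS} if, for each radius and each $\epsilon>0$, a.a.s. $G_n$ has a colouring whose statistics of balls of that radius are within $\epsilon$ of those of the process.

The law $\nu$ of a tuple of colours $(Y_0,\dots,Y_d)$ is \term{admissible} if it is symmetric in $Y_1,\dots,Y_d$ and the pair $(Y_0,Y_1)$ is exchangeable. We then put
\[\Sigma(\nu)\coloneqq H(Y_0,\dots,Y_d)-\tfrac d2H(Y_0,Y_1).\]
The \term{Markov process of $\nu$} is the unique process whose stars have law $\nu$ and in which the two sides of each edge are conditionally independent given the colours of its ends. The first moment bound of \cite{BS} reads
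\begin{equation}\label{eq:first}
\E\,\#\{\text{colourings of }G_n\text{ with empirical star law }\nu\}\leq n^{O(1)}e^{n\Sigma(\nu)}.
\end{equation}
Indeed, in the pairing model there are at most $e^{nH(\nu)}$ ways to prescribe an ordered star at each vertex, and \eqref{eq:types} bounds the probability that the pairing respects the prescription. In the other direction we use the following result.

\begin{theorem}[{\cite[Section 1.4]{BBS}}]\label{thm:BBS}
Let $\nu$ be admissible. If $\Sigma(\nu')\leq2\Sigma(\nu)$ for every admissible coupling $\nu'$ of $\nu$ with itself, then the Markov process of $\nu$ is strongly typical.
\end{theorem}

Let $\Gamma$ be a finite abelian group. A function $y$ from the vertices of a graph to $\Gamma$ is \term{harmonic at $v$} if its values on the neighbours of $v$ sum to $0$. The \term{harmonic process} over $\Gamma$ is the Markov process of the uniform law on $\{Y_1+\dots+Y_d=0\}\subseteq\Gamma^{d+1}$. For exactly harmonic functions, much finer counts than the next one are known \cite{Hu,Me}.

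\begin{lemma}\label{lem:harm}
The expected number of functions from the vertices of $G_n$ to $\Gamma$ that are harmonic at all but $\epsilon n$ vertices is at most $e^{\delta(\epsilon)n}$. Moreover, the harmonic process is strongly typical.
\end{lemma}
\begin{proof}
Let $\nu$ be admissible and supported on harmonic stars. Then $Y_d$ is determined by $Y_1,\dots,Y_{d-1}$, and $H(Y_0)=H(Y_1)$. Hence
\[\Sigma(\nu)\leq H(Y_0)+(d-1)H(Y_1\mid Y_0)-\tfrac d2H(Y_0,Y_1)=\bigl(\tfrac d2-1\bigr)\bigl(H(Y_1\mid Y_0)-H(Y_1)\bigr)\leq0 .\]
By compactness, $\Sigma(\nu)\leq\delta(\epsilon)$ whenever the non-harmonic stars have mass at most $\epsilon$. There are polynomially many empirical star laws, so \eqref{eq:first} gives the first claim.

The uniform law on harmonic stars has $\Sigma=0$. Its couplings with itself are supported on harmonic stars over $\Gamma^2$, so the admissible ones have $\Sigma\leq0$. Theorem \ref{thm:BBS} gives the second claim.
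\end{proof}

Our reduction starts from the following problem.

\begin{definition}[\textbf{Conway's iteration problem}]
An instance $P$ consists of a positive integer $x_0$ and a map $g$ on the positive integers of the form
\[g(Dk+j)=c_jk+g(j)\qquad(1\leq j\leq D,\ k\geq0),\]
given by $D$ and the natural numbers $c_j,g(j)$. The instance \term{halts} if $g^m(x_0)=1$ for some $m\geq0$.
\end{definition}

Conway \cite{Co} proved that halting is undecidable. The halting instances are recursively enumerable, and therefore the non-halting ones are not.

\section{Undecidability of asymptotic solvability}\label{sec:undec}

\begin{theorem}\label{thm:main}
For every fixed $d\geq3$, it is undecidable whether a star problem is asymptotically solvable on the random $d$-regular graph. In fact, the set of asymptotically solvable star problems is not recursively enumerable.
\end{theorem}

We obtain this from a reduction with a gap between its two cases.

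\begin{theorem}\label{thm:red}
From an instance $P$ of Conway's problem one can compute a star problem $\Pi_P$ such that the following are equivalent:
\begin{enumerate}
\item $P$ halts;
\item $\Pi_P$ is obstructed;
\item $\Pi_P$ is not asymptotically solvable.
\end{enumerate}
\end{theorem}

The three steps described in the Introduction are Propositions \ref{prop:source}, \ref{prop:chord} and \ref{prop:graph}. Constants that depend only on $d$ are built into the reduction.

\subsection{Two runs with a common output}

\begin{definition}\label{def:source}
A \term{source} consists of a finite field $F$ of characteristic $2$, whose elements are called letters, a finite set of states $Q$ with an initial state $q_0$, maps
\[\nxt\colon Q\times F\to Q,\qquad \out\colon Q\times F\to F,\qquad \varphi_1,\varphi_2\colon Q\times F\to\{-1,0,1\},\]
and a set of \term{terminal} outputs. We require that:
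\begin{enumerate}[(a)]
\item if $\out(q,a)$ is terminal then $\nxt(q,a)=q_0$, and otherwise $\varphi_1(q,a)=\varphi_2(q,a)=0$;
\item some letter has a terminal output in every state;
\item there is a non-terminal output $*$ such that, for each $q\in Q$, some letter (the \term{jump to $q$}) leads from every state to $q$ with output $*$.
\end{enumerate}
\end{definition}

Start in $q_0$ and read independent uniform letters up to the first terminal output. The word read is an \term{excursion}, and it is almost surely finite by (b). Let $\Omega$ be its output word and $U_i$ the value of $\varphi_i$ at its last step. The \term{correlation} of the source is
\[K\coloneqq\E\bigl[\E(U_1\mid\Omega)\,\E(U_2\mid\Omega)\bigr].\]
Equivalently, take two excursions that have the same output and are conditionally independent given it. Then $K$ is the mean of $U_1$ of the first times $U_2$ of the second.

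\begin{proposition}\label{prop:source}
From $P$ one can compute a source with $K>0$ if $P$ halts, and $K=0$ otherwise.
\end{proposition}

Conditioning on the output introduces a division by a sum of probabilities. The next lemma shows that such denominators suffice to test the equality of two exponents.

\begin{lemma}\label{lem:orth}
Let $0<t\leq1/8$ and $x,x'\in\N$, and put
\[J(x,x')\coloneqq\sum_{n\in\Z}\frac{(-1)^nt^n}{(t^n+t^{2x})(t^n+t^{2x'})}.\]
Then $J(x,x')=0$ if $x\neq x'$, and $J(x,x)>0$.
\end{lemma}
\begin{proof}
The series converges absolutely. With $\psi(n)=t^n/(t^n+1)$ we have
\[(t^{2x'}-t^{2x})J(x,x')=\sum_{n\in\Z}(-1)^n\bigl(\psi(n-2x)-\psi(n-2x')\bigr).\]
Since $\psi(-\infty)=1$ and $\psi(+\infty)=0$, the differences telescope to $x-x'$ over the even $n$, and also over the odd $n$. So the right side is $0$. For $x=x'$, a shift of the index and the bound for alternating series give
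\[t^{2x}J(x,x)=\frac14+2\sum_{n\geq1}\frac{(-1)^nt^n}{(1+t^n)^2}\geq\frac14-\frac{2t}{(1+t)^2}>0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:source}]
For $k\in\N$ put $r_0(k)=x_0$ and $l_\infty(k)=1$, and for $1\leq j\leq D$ put $l_j(k)=Dk+j$ and $r_j(k)=c_jk+g(j)$. A \term{trace} is a sequence
\[\omega=\bigl((j_0,k_0),\,n_1,\,(j_1,k_1),\,\dots,\,n_m,\,(j_m,k_m)\bigr)\]
with $m\geq1$, $j_0=0$, $j_m=\infty$, the other $j_i$ in $\{1,\dots,D\}$, $k_i\in\N$ and $n_i\in\Z$. For $1\leq i\leq m$ let $x_i=r_{j_{i-1}}(k_{i-1})$ and $x_i'=l_{j_i}(k_i)$. Then $P$ halts if and only if some trace has $x_i=x_i'$ for all $i$.

Let $t$ be a power of $1/2$ with $t\leq1/(16D+4)$, and define
\[
M(n,x,0)=\begin{cases}t^{2x}&n\geq0\\ t^{4x}&n<0,\end{cases}\qquad\qquad
M(n,x,1)=\begin{cases}t^{n}&n\geq0\\ t^{6x-n}&n<0.\end{cases}
\]
A trace together with hidden bits $e,e'\in\{0,1\}^m$ receives the weight
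\begin{equation}\label{eq:weight}
\mathrm{wt}(\omega,e,e')=\prod_{i=0}^mt^{k_i+2}\prod_{i=1}^mt^{|n_i|}M(n_i,x_i,e_i)M(n_i,x_i',e_i').
\end{equation}

We first generate these weights with a finite automaton. Write a trace as a word made of blocks. The pair $(j,k)$ becomes $j\mathtt A^k$, an integer $n\geq0$ becomes ${+}\mathtt B^n$, and an integer $n<0$ becomes ${-}\mathtt B^{-n-1}$. The word ends with $\$$. Let $\tau_i$ be the triple formed by the sign symbol of $n_i$ and the bits $e_i,e_i'$, and let $\tau_0=\tau_{m+1}=\bot$. Give the block of $(j_i,k_i)$ the \emph{mode} $(\tau_i,j_i,\tau_{i+1})$, and the block of $n_i$ the mode $\tau_i$.

Distribute the factor $t^{2m+2}$ of \eqref{eq:weight} equally among the $2m+1$ blocks and $\$$. The functions $l_j,r_j$ are affine with coefficients in $\N$. So the weight is the product of $t$ and of one factor $t^{\lambda'+\lambda s}$ for each block, where $s$ is the number of symbols $\mathtt A$ or $\mathtt B$ in the block and $\lambda,\lambda'$ are positive integers determined by its mode.

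The automaton has a start state and one state for each mode. It enters a mode with probability $t^{\lambda'}$, printing the first symbol of the block, and loops there with probability $t^\lambda$, printing $\mathtt A$ or $\mathtt B$. The permitted entries are
\[\text{start}\to(\bot,0,\tau'),\qquad(\tau,j,\tau')\to\tau'\quad(j\neq\infty),\qquad \tau\to(\tau,j,\tau')\quad(j\neq0).\]
From $(\tau,\infty,\bot)$ it returns to the start with probability $t$, printing $\$$. Each state has at most $8D+2$ moves, so their probabilities sum to at most $1/2$.

Add to the state a sign $\chi\in\{\pm1\}$ and a flag $f\in\{0,1\}$, both equal to $1$ in $q_0$. The sign changes whenever $\mathtt B$ or $-$ is printed. The flag becomes $0$ on entering a mode $\tau$ that contains a nonzero bit. On the move printing $\$$, let $\varphi_1=\chi f$ and $\varphi_2=f$, and return to $q_0$. Let both functions vanish on all other moves. This defines $Q$.

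Choose $F$ so large that $|F|\geq2|Q|+2$, all the probabilities are multiples of $1/|F|$, and the output symbols can be identified with distinct letters. Reserve $|Q|$ letters as jumps, and one letter that always prints $\#$. In each state allot to each move its share of the other letters, in a way that ignores $\chi$ and $f$. All remaining letters print $\#$. The terminal outputs are $\#$ and $\$$. We have obtained a source.

It remains to compute $K$. Outputs ending in $\#$ contribute nothing. Outputs containing $*$ contribute nothing either, because reversing the sign in the target of the last jump is an involution on excursions that preserves length and output and negates $U_1$. The other outputs are the words of traces. A trace $\omega$ contributes
\[(-1)^{n_1+\dots+n_m}\,\frac{\mathrm{wt}(\omega,0,0)^2}{\sum_{e,e'}\mathrm{wt}(\omega,e,e')},\]
and the absolute values of these contributions sum to at most $1$. The denominator factorizes over the hidden bits. Also,
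\[\frac{M(n,x,0)^2}{M(n,x,0)+M(n,x,1)}=\frac{t^{4x+\min(n,0)}}{t^n+t^{2x}}\qquad\text{and}\qquad|n|+2\min(n,0)=n .\]
Summing over $n_1,\dots,n_m$ first, we obtain
\[K=\sum_{m,\,(j_i),\,(k_i)}\ \prod_{i=0}^mt^{k_i+2}\prod_{i=1}^mt^{4x_i+4x_i'}J(x_i,x_i').\]
By Lemma \ref{lem:orth}, a term is positive if $x_i=x_i'$ for all $i$, and is zero otherwise.
\end{proof}

We will use $K$ through words of a fixed length $k$, always read from $q_0$. For $w\in F^k$ let $p(w)$ be the fraction of the inputs in $F^k$ that have output $w$. Two inputs $a^1,a^2\in F^k$ with the same output $w$ form a \term{twin pair}. We give it the probability and the score
\[\mu_k(a^1,a^2)\coloneqq\frac{|F|^{-2k}}{p(w)},\qquad\score(a^1,a^2)\coloneqq\sum_{l=1}^k\varphi_1(q^1_l,a^1_l)\,\varphi_2(q^2_l,a^2_l),\]
where $q^i_l$ is the state in which $a^i_l$ is read.

\begin{lemma}\label{lem:score}
If $K=0$, then $\mu_k(|\score|>k^{2/3})\to0$. If $K>0$, there is $c>0$ such that $\mu_k(\score\leq ck)\leq e^{-ck}$ for large $k$.
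\end{lemma}
\begin{proof}
Cut $w$ after each terminal symbol. The source is in $q_0$ at each cut, so a uniform input with output $w$ is obtained by choosing its pieces independently. An unfinished last piece does not affect the score. Hence the score has the law of $X_1+\dots+X_L$, where the $X_i$ are the scores of independent pairs of excursions as in the definition of $K$, and $L\leq k$ is the number of excursions completed in $k$ steps. We have $|X_i|\leq1$ and $\E X_i=K$. By Definition \ref{def:source}(b), $L\geq k/(2|F|)$ except with exponentially small probability. Both claims follow from Hoeffding's inequality for the partial sums and a union bound over the values of $L$.
\end{proof}

\subsection{Forcing conditional independence by local constraints}

A \term{diagram} over a finite set $\Lambda$ is a tuple $(T,\sigma,R,b)$, where $\sigma$ is a permutation of the finite set $T$, $R$ is a perfect matching of $T$ viewed as an involution, and $b\colon T\to\Lambda$ is a labelling. The group $\langle\sigma,R\mid R^2\rangle$ acts on $T$, and $|g|$ denotes word length in this group.

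A \term{diagram problem} $\Theta$ specifies $\Lambda$ and asks for a colouring $f$ of $T$ with finitely many colours. It has local and counting conditions as before, which now depend at $s$ on the values $(b(gs),f(gs))$ for $|g|$ at most a fixed radius. Costs are defined as before. Changing $\sigma$, $R$ or $b$ at $m$ points changes $\cost_\Theta$ by $O(m)$.

For even $N$, let $\mathcal D_N$ be the random diagram with $T=\Z/N\Z$, $\sigma(s)=s+1$, a uniform matching and independent uniform labels. Put $m_N(\Theta)\coloneqq\E\cost_\Theta(\mathcal D_N)$.

\begin{proposition}\label{prop:chord}
From a source one can compute a diagram problem $\Theta$ such that $m_N(\Theta)=o(N)$ if $K=0$, and $\liminf m_N(\Theta)/N>0$ if $K>0$.
\end{proposition}

We view $\mathcal D_N$ as a cubic graph, with adjacency operator $(Az)(s)=z(\sigma s)+z(\sigma^{-1}s)+z(Rs)$ on $F^T$. Take $h$ and $\alpha$ from Lemma \ref{lem:facts} for degree $3$. Fix $\rho$ such that, in a cubic graph with property (ii) of that lemma, any two sets of more than $\alpha N$ vertices are at distance at most $\rho$.

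The label of $s$ consists of a bit saying whether $s$ is \term{marked} and, for $i=0,1,2$, a \term{shift} $r^i_s\in F$ and \term{coefficients} $B^i_{s,g}\in F$ for $|g|\leq\rho$. The coefficients define operators
\[(B^iz)(s)=\sum_{|g|\leq\rho}B^i_{s,g}\,z(gs).\]
A point $s$ is a \term{site} if it is marked and $gs$ is unmarked whenever $1\leq|g|\leq6$. Distinct sites are at distance at least $7$. Let $S$ be the set of sites and $k=|S|$. We identify $F^k$ with $F^S$ by listing the sites in increasing order, and we extend elements of $F^S$ by zero to $T$.

A colouring for $\Theta$ consists of vectors $a^i,z^i,\zeta^i\in F^T$ for $i=0,1,2$, sequences of states $q^1,q^2\in Q^T$, and a set $I\subseteq T$. The conditions are the following.
\begin{enumerate}[(D1)]
\item If $s\in S$, then $q^i_{\sigma s}=\nxt(q^i_s,a^i_s)$ and $a^0_s=\out(q^i_s,a^i_s)$ for $i=1,2$. If $s\notin S$, then $q^i_{\sigma s}=q^i_s$ for $i=1,2$, and $a^0_s=a^1_s=a^2_s=0$.
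\item $s\in I$ if and only if $\sigma s\in I$.
\item $Az^i=a^i$ and $A\zeta^i=B^iz^i$ hold at $s$, for $i=0,1,2$.
\item If $s\in S\cap I$, then $\zeta^0_s=r^0_s$. If $s\in S\setminus I$, then $\zeta^1_s=r^1_s$ and $\zeta^2_s=r^2_s$.
\item $\sum_{s\in S}\varphi_1(q^1_s,a^1_s)\,\varphi_2(q^2_s,a^2_s)=0$.
\end{enumerate}

Informally, $a^1,a^2$ is a twin pair with output $a^0$, and (D3) and (D4) impose hash equations on these three words. At a bounded cost $I$ can be any arc, so the colouring decides how to divide the equations. If it puts too many on the output, no output satisfies them. If it puts too few there, the remaining equations leave no inputs. At the balance point, only twin pairs that are typical for $\mu_k$ are numerous enough to contain a solution.

By Lemma \ref{lem:harm} for $\Gamma=\Z/2\Z$ and Markov's inequality, the adjacency matrix of the random cubic graph a.a.s. has corank $o(N)$ in characteristic $2$. A point whose ball of radius $6$ is a tree is a site with a fixed positive probability, and these events are independent at distance greater than $12$. So Lemma \ref{lem:facts} provides $\beta>0$ and $\kappa_N=o(N)$ such that, with probability bounded away from $0$,
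\begin{equation}\label{eq:good}
\text{the graph is simple and satisfies (ii) and (iii),}\qquad\dim\ker A\leq\kappa_N,\qquad k\geq\beta N .
\end{equation}
For the rest of this subsection we condition on a matching and marks satisfying \eqref{eq:good}.

A symmetric matrix has a nonsingular principal submatrix of size equal to its rank. Choose one in $A$, and add $1$ to the diagonal entries outside it. The Schur complement becomes the identity. We thus obtain a symmetric invertible matrix $L$ that differs from $A$ only in at most $\kappa_N$ diagonal entries.

\begin{lemma}\label{lem:distance}
If $z\neq0$ and $Lz$ vanishes outside $S$, then $z$ has more than $\alpha N$ nonzero entries.
\end{lemma}
\begin{proof}
Suppose not. Join two points of the support of $z$ when their distance is at most $2$, and let $U$ be a component of the resulting graph. Let $V_1$ be the set of points outside $U$ with exactly one neighbour in $U$, and $V_2$ the set of those with more. A point of $V_1$ lies outside the support and has exactly one neighbour in the support. So $Lz$ is nonzero there, and $V_1\subseteq S$.

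Let $e$ be the number of edges inside $U$, and $e'$ the number between $U$ and $V_2$. Then $e'\geq2|V_2|$ and $|V_2|\leq\frac32|U|$. By (iii), $e+e'\leq\frac{13}{12}(|U|+|V_2|)$. Therefore
\[|V_1|=3|U|-2(e+e')+e'\geq\tfrac56|U|-\tfrac16|V_2|\geq\tfrac7{12}|U| .\]
If $|U|=1$, then $V_1$ contains two sites at distance at most $2$, which is impossible. If $|U|\geq2$, each point of $V_1$ has two points of $U$ within distance $3$. The balls of radius $3$ around sites are disjoint, so $|V_1|\leq|U|/2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:hash}
For $x\in F^S$ let $\hash_i(x)\coloneqq(L^{-1}B^iL^{-1}x-r^i)|_S$. For each $i$, the values $\hash_i(x)$ are uniform in $F^S$ and pairwise independent. The three functions are independent of each other.
\end{lemma}
\begin{proof}
The three functions use different labels. Because of the uniform shift, it suffices to show that $(L^{-1}B^iL^{-1}x)|_S$ is uniform for $x\neq0$. This vector is a linear function of the coefficients. Its scalar product with a nonzero $\xi\in F^S$ is
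\[\sum_{s\in T}\sum_{|g|\leq\rho}B^i_{s,g}\,(L^{-1}\xi)(s)\,(L^{-1}x)(gs).\]
By Lemma \ref{lem:distance} and the choice of $\rho$, some $B^i_{s,g}$ occurs here with a nonzero factor. So the linear function is onto.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chord}, case $K=0$]
Call a twin pair \emph{quiet} if $|\score|\leq k^{2/3}$. Call a word $w$ with $p(w)>0$ quiet if at least half of its twin pairs are. By Lemma \ref{lem:score}, the quiet words have total mass at least $1/2$ under $p$. Hence for some $j\in\{0,\dots,k\}$ the set
\[X_0=\{w\text{ quiet}:|F|^{-j-1}<p(w)\leq|F|^{-j}\}\]
has mass at least $1/(2k+2)$, and so has at least $|F|^j/(2k+2)$ elements. Each of them is the output of more than $|F|^{k-j-1}$ inputs.

Let $I$ be an arc containing exactly $j$ sites, and let $\ell=\lceil\sqrt k\,\rceil$. Obtain $S_0$ from $S\cap I$, and $S_1=S_2$ from $S\setminus I$, by deleting $\ell$ sites, or all sites if there are fewer. By Lemma \ref{lem:hash} and Chebyshev's inequality, a fixed nonempty $X\subseteq F^S$ contains an $x$ with $\hash_i(x)=0$ on $S_i$, except with probability at most $|F|^{|S_i|}/|X|$. If $S_i$ is empty there is no exception.

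We apply this three times, using the independence of the hash functions. First find $a^0\in X_0$ with $\hash_0(a^0)=0$ on $S_0$. As $a^0$ is quiet, at least a third of its inputs form quiet pairs with at least a quarter of its inputs. Among these find $a^1$ with $\hash_1(a^1)=0$ on $S_1$. Among the quiet partners of $a^1$ find $a^2$ with $\hash_2(a^2)=0$ on $S_2$. The probability of failure is at most $(2k+2+7|F|)|F|^{-\ell}$, which tends to $0$.

Let $q^1,q^2$ record the two runs, and put $z^i=L^{-1}a^i$ and $\zeta^i=L^{-1}B^iz^i$. Then (D1) fails at most at the one point where the cycle closes up, (D2) at two points, (D3) at $\kappa_N$ points and (D4) at $2\ell$ points. Condition (D5) costs at most $k^{2/3}$. So $\cost_\Theta(\mathcal D_N)=o(N)$ with probability bounded away from $0$, and \eqref{eq:conc} gives $m_N(\Theta)=o(N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chord}, case $K>0$]
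Take $c$ from Lemma \ref{lem:score}, and let $0<\epsilon\leq c\beta/3$. Condition also on the coefficients, so that only the shifts are random. Say that $x\in F^S$ \emph{passes test $i$ on $S'\subseteq S$} if there are $z,\zeta\in F^T$ such that each of
\[Az=x,\qquad A\zeta=B^iz,\qquad\zeta|_{S'}=r^i|_{S'}\]
fails in at most $3\epsilon N$ coordinates. Since $\dim\ker A\leq\kappa_N$, the first two requirements leave at most $e^{\delta(\epsilon)N}$ possibilities for $\zeta$. So a given $x$ passes with probability at most $e^{\delta(\epsilon)N}|F|^{-|S'|}$. Tests with different indices are independent.

Suppose that some colouring has cost at most $\epsilon N$. Call a site \emph{broken} if it is the first site, or if (D1) fails at it or between it and the following site. At each broken site replace $a^0$ by $*$, and for $i=1,2$ replace $a^i$ by the jump to the value of $q^i$ at the following site. This changes at most $\epsilon N+1$ positions. It turns $a^1,a^2$ into a twin pair with output $w=a^0$ and with score at most $3\epsilon N\leq ck$. The word $w$ passes test $0$ on $S\cap I$, and $a^i$ passes test $i$ on $S\setminus I$ for $i=1,2$. By (D2), $I$ belongs to a fixed family of at most $e^{\delta(\epsilon)N}$ sets.

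Fix $I$ in this family and let $j=|S\cap I|$. We bound the probability that such a twin pair exists.
\begin{itemize}
\item At most $|F|^je^{-ck/2}$ words have $p(w)\geq|F|^{-j}e^{ck/2}$. The probability that one of them passes test $0$ is at most $e^{\delta(\epsilon)N-ck/2}$.
\item A twin pair with $p(w)<|F|^{-j}e^{ck/2}$ has $\mu_k$-mass greater than $|F|^{j-2k}e^{-ck/2}$. By Lemma \ref{lem:score}, at most $|F|^{2k-j}e^{-ck/2}$ such pairs have score at most $ck$. Each passes the three tests with probability at most $e^{\delta(\epsilon)N}|F|^{-j-2(k-j)}$. The total is again at most $e^{\delta(\epsilon)N-ck/2}$.
\end{itemize}
Sum over $I$ and recall that $k\geq\beta N$. For small $\epsilon$, the conditional probability that $\cost_\Theta(\mathcal D_N)\leq\epsilon N$ tends to $0$. As \eqref{eq:good} has probability bounded away from $0$, we get $\liminf m_N(\Theta)/N>0$.
\end{proof}

\subsection{Random diagrams inside random regular graphs}

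\begin{proposition}\label{prop:graph}
From a diagram problem $\Theta$ one can compute a local problem on $d$-regular graphs that is asymptotically solvable if $m_N(\Theta)=o(N)$, and obstructed if $\liminf m_N(\Theta)/N>0$.
\end{proposition}

Let $\Gamma$ be the additive group of a prime field with $|\Gamma|\geq4d^2$, and order it linearly. Let $G$ be a simple $d$-regular graph, and $y$ a function from its vertices to $\Gamma$. A vertex is \term{clean} if its neighbours have pairwise distinct values. For $i\in\{0,1\}$, an \term{$i$-link} is an edge whose ends are both clean and both have value $i$. No two links share a vertex. Let $G^y$ be the subgraph induced on the clean vertices, with all links removed.

The values of $y$ order the neighbours of each vertex of $G^y$ cyclically. The successor of a dart $(u,v)$ of $G^y$ is the dart $(v,u')$, where $u'$ follows $u$ around $v$ in $G^y$. This defines a permutation of the darts, whose cycles are called \term{faces}. The \term{base dart} of a non-isolated vertex of $G^y$ is the one leading to its least neighbour in $G^y$.

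Let $W$ be a set of non-isolated vertices of $G^y$. We attach to $(y,W)$ the following objects.
\begin{itemize}
\item $R_1$ is the set of $1$-links with both ends in $W$, and $T_1$ is the set of their ends.
\item $R_0$ is the set of $0$-links both of whose ends lie in $W$ and have a neighbour in $T_1$, and $T_0$ is the set of their ends.
\item $\iota\colon T_0\to T_1$ sends a vertex to its neighbour in $T_1$. By cleanness it is well defined and injective.
\item $\sigma_i$ is the permutation of $T_i$ obtained by following the face of a base dart up to the next base dart of a vertex of $T_i$.
\end{itemize}
Each $b\colon T_1\to\Lambda$ then gives a diagram $\mathcal D(y,W,b)\coloneqq(T_0,\sigma_0,R_0,b\circ\iota)$. The $0$-links provide its matching, and the $1$-links will be used to make its labels behave randomly. We first check that the diagram can be large and have few cycles.

\begin{lemma}\label{lem:faces}
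A tree component of $G^y$ has at most one face. A.a.s. for $G=G_n$, and uniformly in $y$, the other components have $o(n)$ faces in total.
\end{lemma}
\begin{proof}
Suppose that the edges used by a face form a tree. Being a closed walk, the face crosses each of them in both directions. So if it leaves $v$ towards one neighbour, it also leaves $v$ towards the next one. It therefore contains all darts of its component, and that component is a tree. Consequently, in any other component, a face of length at most $\ell$ uses all edges of a cycle of length at most $\ell$. A cycle is used in this way by at most two faces, and there are at most $dn/\ell$ longer faces. Now apply Lemma \ref{lem:facts}(i) and let $\ell\to\infty$.
\end{proof}

\begin{lemma}\label{lem:large}
There is a rational $\gamma>0$, depending only on $d$, with the following property. For all $\epsilon>0$ and $\ell\geq2$, a.a.s. there is a function $y$ on $G_n$, harmonic at all but $\epsilon n$ vertices, such that $|T_0|\geq2\gamma n$ when $W$ is the union of the components of $G_n^y$ with at least $\ell$ vertices.
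\end{lemma}
\begin{proof}
For this $W$, membership in $T_0$ depends on a ball of bounded radius. By Lemma \ref{lem:harm} it is enough to show that, in the harmonic process, a given vertex lies in $T_0$ with probability bounded below independently of $\ell$.

Take a path of six vertices whose third vertex is the given one, and prescribe the values $1,1,0,0,1,1$ on it. For each of the six vertices, prescribe on its neighbours off the path distinct values outside $\{0,1\}$ with sum $-1$. If there is one such neighbour, take $-1$. If there are more, a choice exists because $|\Gamma|$ is odd and at least $4d^2$. The six vertices are then clean and harmonic, and the prescription has positive probability. Condition on it, and orient the rest of the tree away from the path.

The process can be generated outwards. The values of the children of a vertex are uniform subject to harmonicity at that vertex, independently for different vertices. Call a vertex off the path \emph{open} if it is clean and no child has value $0$ or $1$. Each child has a uniform value, and two given children agree with probability $1/|\Gamma|$. So, whatever the earlier values, a vertex fails to be open with probability at most $\bigl(\binom d2+2(d-1)\bigr)/|\Gamma|\leq1/4$.

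Every vertex has at least two children, and $\frac34\bigl(1-(\frac13)^2\bigr)=\frac23$. By induction on the length, each neighbour of the path starts an outward path of open vertices of any given length with probability at least $2/3$. These events are independent, and the paths, together with their edges to the initial path, lie in $\Tree^y$. So with conditional probability at least $(2/3)^6$ all six vertices lie in $W$. In that case the third one lies in $T_0$.
\end{proof}

\begin{definition}
Let $G$ have $n$ vertices. A pair $(y,W)$ is an \term{$\epsilon$-scaffold} if $y$ is harmonic at all but $\epsilon n$ vertices, at most $\epsilon n$ edges of $G^y$ leave $W$, at most $\epsilon n$ faces visit $W$, and $|T_0|\geq\gamma n/2$.

A labelling $b\colon T_1\to\Lambda$ is \term{$\eta$-balanced} if $b(\sigma_1s)=b(R_1s)$ for all but $\eta n$ points $s\in T_1$, and each element of $\Lambda^2$ equals $(b(s),b(R_1s))$ for a number of points $s$ that is within $\eta n$ of $|T_1|/|\Lambda|^2$.
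\end{definition}

In an $\epsilon$-scaffold, each $\sigma_i$ has at most $\epsilon n$ cycles, and $|T_1|\geq|T_0|\geq\gamma n/2$. To \term{resample} a triple $(G,y,W)$ is to replace $R_0$ and $R_1$ by independent uniform perfect matchings of $T_0$ and $T_1$. The new graph is simple, because the only neighbour of value $i$ of a vertex in $T_i$ is its partner. Every vertex keeps the multiset of values of its neighbours. So resampling preserves $G^y$, $T_i$, $\sigma_i$, $\iota$ and the property of being an $\epsilon$-scaffold.

\begin{lemma}\label{lem:all}
Let $\epsilon_0,c>0$. Suppose that a property of triples $(G,y,W)$ fails with probability at most $e^{-cn}$ after resampling any $\epsilon_0$-scaffold. Then, for all small $\epsilon>0$, a.a.s. it holds for every $\epsilon$-scaffold of $G_n$.
\end{lemma}
\begin{proof}
Given $G$ and $y$, the set $W$ is determined by the edges of $G^y$ leaving it, together with one vertex of $W$ in each component that it meets. For an $\epsilon$-scaffold there are at most $\epsilon n$ such edges and at most $\epsilon n$ such components. By Lemma \ref{lem:harm}, the expected number of $\epsilon$-scaffolds of $G_n$ is therefore at most $e^{\delta(\epsilon)n}$.

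Partition the triples in which $(y,W)$ is an $\epsilon$-scaffold into classes whose members differ only in $R_0$ and $R_1$. Resampling picks a uniform member of the class. So the property fails on at most a fraction $e^{-cn}$ of each class. As $G_n$ is uniform, the expected number of its $\epsilon$-scaffolds without the property is at most $e^{(\delta(\epsilon)-c)n}$.
\end{proof}

The next two lemmas show that balanced labels behave like random ones, and that they exist.

\begin{lemma}\label{lem:random}
For each $\theta>0$ there is $\eta>0$ such that, a.a.s., every $\eta$-scaffold of $G_n$ and every $\eta$-balanced $b$ satisfy
\[\bigl|\cost_\Theta(\mathcal D(y,W,b))-m_{|T_0|}(\Theta)\bigr|\leq\theta n .\]
\end{lemma}
\begin{proof}
Resample an $\eta$-scaffold, and call $(R_0,b)$ \emph{deviant} if the inequality fails. The permutation $\sigma_0$ becomes a single cycle after a change at $\eta n$ points or fewer. For small $\eta$ this changes the cost by at most $\theta n/2$. If $b$ is uniform in $\Lambda^{T_1}$, the changed diagram is a copy of $\mathcal D_{|T_0|}$. So by \eqref{eq:conc} there is $c>0$, independent of $\eta$, with
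\[|\Lambda|^{-|T_1|}\sum_b\Prob\bigl((R_0,b)\text{ is deviant}\bigr)\leq e^{-2cn}.\]

Now fix $b$. If it is $\eta$-balanced, then $b'=b\circ R_1$ is one of the at most $e^{\delta(\eta)n}$ functions within Hamming distance $\eta n$ of $b\circ\sigma_1$. Moreover, the types $(b(s),b'(s))$ have empirical entropy at least $2\log|\Lambda|-\delta(\eta)$, and $R_1$ joins each type to its reverse. By \eqref{eq:types} and a union bound over $b'$,
\[\Prob(b\text{ is $\eta$-balanced})\leq e^{\delta(\eta)n}|\Lambda|^{-|T_1|}.\]
The matchings $R_0$ and $R_1$ are independent. Hence the probability that $(R_0,b)$ is deviant for some $\eta$-balanced $b$ is at most $e^{(\delta(\eta)-2c)n}$, which is at most $e^{-cn}$ for small $\eta$. Apply Lemma \ref{lem:all}, and decrease $\eta$ accordingly.
\end{proof}

\begin{lemma}\label{lem:exists}
For each $\eta>0$ there is $\epsilon>0$ such that, a.a.s., every $\epsilon$-scaffold of $G_n$ has an $\eta$-balanced labelling.
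\end{lemma}
\begin{proof}
Let $\ell=\lceil2/\eta\rceil$ and $\pi=\sigma_1\circ R_1$. Let $Y$ be the number of $s\in T_1$ with $\pi^js=R_1s$ for some $1\leq j<\ell$. We first show that $Y\leq\eta n/4$ is enough.

Cut each cycle of $\pi$ of length greater than $\ell$ into arcs of at most $\ell$ points. This takes at most $2n/\ell\leq\eta n$ cuts in all. Give each arc and each uncut cycle one independent uniform label. Then $b(\pi s)=b(s)$ away from the cuts, which is the first requirement after substituting $R_1s$ for $s$. At most $2Y\leq\eta n/2$ points $s$ lie in the same piece as $R_1s$, and for the others $(b(s),b(R_1s))$ is uniform. Each label affects at most $2\ell$ of these pairs. So the second requirement holds with probability tending to $1$.

Now resample an $\epsilon_0$-scaffold, where $\epsilon_0=\eta/(16\ell)$. Given $s$, expose $R_1$ along the sequence $s,R_1s,\pi s,R_1\pi s,\dots,\pi^{\ell-1}s$ until a point is repeated. A repetition occurs only if the newly exposed partner is a fixed point of $\sigma_1$, or is sent by $\sigma_1$ to one of at most $2\ell$ earlier points. Hence
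\[\E Y\leq|T_1|\,\frac{\ell(\epsilon_0n+2\ell)}{|T_1|-2\ell}\leq\frac{\eta n}8 .\]
An exchange of partners changes $Y$ by at most $4\ell$. By \eqref{eq:conc}, the event $Y>\eta n/4$ has exponentially small probability, and Lemma \ref{lem:all} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
A colouring specifies a function $y$, a set $W$ of non-isolated vertices of $G^y$, at most one pointer from each vertex to a neighbour, a labelling $b$ of $T_1$, and a colouring $f$ of $T_0$ with the colours of $\Theta$. The conditions are the following.
\begin{enumerate}[(G1)]
\item $y$ is harmonic.
\item Each $v\in W$ has all its $G^y$-neighbours in $W$, and points to one of them that does not point back.
\item $|T_0|\geq\gamma n$.
\item $b(\sigma_1s)=b(R_1s)$ for $s\in T_1$, and each element of $\Lambda^2$ equals $(b(s),b(R_1s))$ for exactly $|T_1|/|\Lambda|^2$ points $s$.
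\item $f$ satisfies the conditions of $\Theta$ on $\mathcal D(y,W,b)$.
\end{enumerate}

The only non-local ingredients are the permutations $\sigma_i$, and we handle them with auxiliary colours. Let $r$ be the radius of $\Theta$. Each $s\in T_0$ stores a table, meant to list the labels and colours of the points $gs$ with $|g|\leq r$. For $i=0,1$, each dart of $G^y$ has two registers, meant to hold the tables (for $i=0$) or labels (for $i=1$) of the preceding and the following point of $T_i$ on its face. Local conditions require the registers to be copied between consecutive darts, except at base darts of $T_i$, where they are refilled. Each $s\in T_0$ checks its table against its own label and colour, the table of $R_0s$, and the tables received from $\sigma_0^{\pm1}s$. Conditions (G4) and (G5) are then read from the registers and tables.

Correctly filled registers and tables cause no additional cost. Conversely, a violation at one vertex misinforms a bounded number of points of $T_i$, and a table can be wrong only within $r$ steps, in the diagram, of a misinformed or violating point. So there is a constant $C$ such that, in a colouring of cost at most $\epsilon n$, the conditions (G1)--(G5) as stated hold with total error at most $C\epsilon n$.

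Suppose first that $m_N(\Theta)\geq c_0N$ for large $N$, with $c_0>0$. Let $\theta=c_0\gamma/4$, and take $\eta$ from Lemma \ref{lem:random}. Consider a colouring of cost at most $\epsilon n$. A tree component of $G^y$ that meets $W$ contains a violation of (G2), since otherwise following the pointers would produce a cycle. By Lemma \ref{lem:faces}, at most $C\epsilon n+o(n)$ faces visit $W$. So for small $\epsilon$ the pair $(y,W)$ is an $\eta$-scaffold and $b$ is $\eta$-balanced. On the event of Lemma \ref{lem:random},
\[C\epsilon n\geq\cost_\Theta(\mathcal D(y,W,b))\geq c_0\gamma n/2-\theta n=\theta n .\]
This is false for small $\epsilon$, so the problem is obstructed.

Suppose now that $m_N(\Theta)=o(N)$, and let $0<\theta<1$. Take $\eta\leq\theta$ from Lemma \ref{lem:random}, and then $\epsilon\leq\eta$ from Lemma \ref{lem:exists}. Take $y$ and $W$ from Lemma \ref{lem:large} with $\ell=\lceil2/\epsilon\rceil$. The set $W$ is a union of at most $\epsilon n/2$ components, so by Lemma \ref{lem:faces} the pair $(y,W)$ is a.a.s. an $\epsilon$-scaffold. Direct a spanning tree of each of these components towards a root. Then (G2) fails only at the roots. Choose an $\eta$-balanced $b$ and an optimal $f$, whose cost on the diagram is at most $\theta n+o(n)$. The total cost is a.a.s. at most $C'\theta n$, with $C'$ independent of $\theta$. So the problem is asymptotically solvable.
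\end{proof}

The three steps can now be put together.

\begin{proof}[Proof of Theorems \ref{thm:red} and \ref{thm:main}]
Apply Propositions \ref{prop:source}, \ref{prop:chord} and \ref{prop:graph}, and then Lemma \ref{lem:normal}. The resulting star problem $\Pi_P$ is obstructed if $P$ halts, and asymptotically solvable if it does not. This gives $(1)\Rightarrow(2)$ and $(3)\Rightarrow(1)$, and $(2)\Rightarrow(3)$ is immediate. An enumeration of the asymptotically solvable problems would thus yield an enumeration of the non-halting instances, which is impossible.
\end{proof}

\section{Non-axiomatizability and typical processes}\label{sec:cons}

A proof that random regular graphs contain some structure often consists of a finite certificate, such as a second moment inequality for an auxiliary colouring. Theorem \ref{thm:main} limits every such method whose certificates can be checked by an algorithm.

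\begin{corollary}
Let $d\geq3$. No sound proof system with a recursively enumerable set of theorems proves all true statements of the form ``$\Pi$ is asymptotically solvable''. In particular, if ZFC is arithmetically sound, some star problem is asymptotically solvable and this fact is independent of ZFC.
\end{corollary}

Here we use that asymptotic solvability is an arithmetical statement, since the law of $\cost_\Pi(G_n)$ is computable from $\Pi$ and $n$.

For a star problem $\Pi$, let $X_\Pi$ be the set of colourings of $\Tree$ in which every star is allowed. This is a subshift of finite type. It supports a process if and only if some admissible law is supported on the allowed stars, which is a linear feasibility problem. For typical processes the situation is different.

\begin{corollary}\label{cor:typical}
Let $d\geq3$. It is undecidable whether $X_\Pi$ supports a typical process.
\end{corollary}
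\begin{proof}
A typical process on $X_{\Pi_P}$ gives colourings of cost $o(n)$ along a subsequence. So there is none if $\Pi_P$ is obstructed.

Suppose that $\Pi_P$ is asymptotically solvable. By \cite[Section 2.1]{BS}, there is a subsequence along which independent graphs $G_n$ almost surely converge locally-globally to a deterministic limit, and all processes modelled on this limit are typical. After passing to a sparser subsequence, $\cost_{\Pi_P}(G_n)/n\to0$ almost surely. Any limit point of the statistics of optimal colourings is then a typical process supported on $X_{\Pi_P}$. Theorem \ref{thm:red} completes the proof.
\end{proof}

Optimization over typical processes under hard constraints is therefore not even approximable.

\begin{corollary}
Let $d\geq3$. No algorithm, given a colour $0$ and a star problem $\Pi$ such that $X_\Pi$ supports a typical process, computes with error less than $1/2$ the least density of $0$ in such a process.
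\end{corollary}
\begin{proof}
Add to $\Pi_P$ a new colour $0$ and the star coloured entirely with $0$. The constant process is typical and satisfies the new problem. Colourings that model any typical process for the new problem have $o(n)$ edges between the colour $0$ and the other colours. By Lemma \ref{lem:facts}(ii), the density of $0$ is therefore $0$ or $1$. By the proof of Corollary \ref{cor:typical}, density $0$ occurs exactly when $P$ does not halt.
\end{proof}

Some related questions are not answered by our reduction. The linear cost obtained for a halting instance can be arbitrarily small, so we do not know whether $\limsup\E\cost_\Pi(G_n)/n$ can be approximated to a prescribed accuracy. Our solutions use their $o(n)$ errors, so the proof does not apply to solvability with no errors at all. Finally, our constraints involve whole stars. It would be interesting to know whether undecidability persists for constraints on single edges, that is, for homomorphisms to a given finite graph.

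\begin{thebibliography}{99}

\bibitem{BBS} \'A. Backhausz, C. Bordenave and B. Szegedy. Typicality and entropy of processes on infinite trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58, 2022. arXiv:2102.02653.

\bibitem{BS} \'A. Backhausz and B. Szegedy. On large-girth regular graphs and random processes on trees. \emph{Random Structures Algorithms} 53, 2018. arXiv:1406.4420.

\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. \emph{Ann. Probab.} 41, 2013.

\bibitem{Bo} B. Bollob\'as. The isoperimetric number of random regular graphs. \emph{European J. Combin.} 9, 1988.

\bibitem{BR} B. Bollob\'as and O. Riordan. Sparse graphs: metrics and random models. \emph{Random Structures Algorithms} 39, 2011.

\bibitem{Bow} L. Bowen. The ergodic theory of free group actions: entropy and the $f$-invariant. \emph{Groups Geom. Dyn.} 4, 2010.

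\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick. The Aldous--Lyons conjecture I: subgroup tests. arXiv:2408.00110.

\bibitem{BCV} L. Bowen, M. Chapman and T. Vidick. The Aldous--Lyons conjecture II: undecidability. arXiv:2501.00173.

\bibitem{Co} J. H. Conway. Unpredictable iterations. In \emph{Proceedings of the Number Theory Conference (Boulder, 1972)}, pages 49--52.

\bibitem{Cs} E. Cs\'oka. An undecidability result on limits of sparse graphs. \emph{Electron. J. Combin.} 19, 2012. arXiv:1108.4995.

\bibitem{DI} E. Druk and Y. Ishai. Linear-time encodable codes meeting the Gilbert--Varshamov bound and their cryptographic applications. In \emph{Proceedings of ITCS}, 2014.

\bibitem{Fr} R. Freivalds. Probabilistic two-way machines. In \emph{Proceedings of MFCS}, 1981.

\bibitem{HLS} H. Hatami, L. Lov\'asz and B. Szegedy. Limits of locally-globally convergent graph sequences. \emph{Geom. Funct. Anal.} 24, 2014.

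\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.

\bibitem{Hu} J. Huang. Invertibility of adjacency matrices for random $d$-regular graphs. \emph{Duke Math. J.} 170, 2021.

\bibitem{IKOS} Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai. Cryptography with constant computational overhead. In \emph{Proceedings of STOC}, 2008.

\bibitem{Ja} S. Janson. Random regular graphs: asymptotic distributions and contiguity. \emph{Combin. Probab. Comput.} 4, 1995.

\bibitem{LTV} C. Lyons, G. Terlov and Z. Vidny\'anszky. The ineffectiveness of the regularity lemma for bounded degree graphs. arXiv:2505.06215.

\bibitem{Me} A. M\'esz\'aros. The distribution of sandpile groups of random regular graphs. \emph{Trans. Amer. Math. Soc.} 373, 2020.

\bibitem{NS} M. Naor and L. Stockmeyer. What can be computed locally? \emph{SIAM J. Comput.} 24, 1995.

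\bibitem{OAI} OpenAI. Computing the random 3-SAT threshold. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{Re} D. M. Reznik. Constant-time solvability of locally checkable problems on trees is undecidable, and so is the solvability of synchronous Byzantine tasks with five processes. arXiv:2612.12370.

\bibitem{Si} M. Sipser. A complexity theoretic approach to randomness. In \emph{Proceedings of STOC}, 1983.

\bibitem{SS} M. Sipser and D. A. Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem{Vi} A. Vidal. Undecidability and non-axiomatizability of modal many-valued logics. \emph{J. Symb. Log.} 87, 2022.

\bibitem{Wo} N. C. Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics, 1999}, Cambridge University Press, pages 239--298.

\bibitem{ZY} Z. Zhang and R. W. Yeung. On characterization of entropy function via information inequalities. \emph{IEEE Trans. Inform. Theory} 44, 1998.

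\end{thebibliography}

\section{Appendix}

\subsection*{Proof of Lemma \ref{lem:normal}}

We transform the problem three times. In each step, a.a.s. each of the two costs is at most a constant times the other, plus $o(n)$.

\emph{Removing counting conditions.} Consider a condition $\sum_vc(v)=0$ with $|c|\leq B$, and let $B'=\lceil B/h\rceil$, with $h$ as in Lemma \ref{lem:facts}. Add to each dart an integer in $[-B',B']$. Replace the counting condition by two local ones: opposite darts carry opposite integers, and the integers on the darts leaving $v$ sum to $c(v)$. If these fail at $m$ vertices, then $|\sum_vc(v)|=O(m)$.

Conversely, changing $c$ at $|\sum_vc(v)|$ vertices or fewer gives an integer function $c'$ with $|c'|\leq B$ and sum $0$. For every set of vertices $X$ we have
\[\Bigl|\sum_{v\in X}c'(v)\Bigr|\leq B\min(|X|,n-|X|).\]
By Lemma \ref{lem:facts}(ii), this is at most $B'$ times the number of edges leaving $X$. The max-flow min-cut theorem then provides an integer flow bounded by $B'$ with divergence $c'$.

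\emph{Removing dart colours.} Give each vertex a name in $\{1,\dots,d^2+1\}$, and require distinct vertices at distance at most $2$ to have different names. A greedy choice always achieves this. Each vertex can now store the colours of its outgoing darts as a function of the name of the neighbour.

\emph{Reducing the radius.} Suppose that all conditions have radius $r\geq2$. The new colours are the isomorphism types of properly named coloured balls of radius $r$ in $\Tree$. A star is allowed if it lists the types seen from the centre and from its neighbours in some properly named coloured ball of radius $r+1$ whose centre satisfies the conditions.

An old colouring gives a new one by assigning to each vertex its own ball, where this is one of the types, and an arbitrary type elsewhere. A new colouring gives an old one by taking the colour of the centre of each type. Names identify the neighbours of a vertex within its type. So, by induction on the depth, the type at $v$ is the true coloured ball of $v$ whenever the ball of radius $r+1$ around $v$ is a tree and all stars within distance $r$ of $v$ are allowed. In both directions, a violation can arise only within bounded distance of a previous violation or of a cycle of bounded length. Lemma \ref{lem:facts}(i) concludes the proof. \qed

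\end{document}
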